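\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Reflection positivity and the quantum critical point\\ of the Sherrington--Kirkpatrick model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Sherrington--Kirkpatrick spin glass in a transverse field at zero temperature. In 1993 Miller and Huse predicted that, as the coupling $J$ increases to its critical value $J_c$, the gap closes like $\big((J_c-J)/|\log(J_c-J)|\big)^{1/2}$, and that the critical autocorrelation function decays like $t^{-2}$ in imaginary time. Our first main result proves both laws for their self-consistent one-spin problem, including the logarithm. Our second main result shows that, for all $J<J_c$, this problem gives the ground state energy of the $N$-spin model and its autocorrelation function in an infinitesimal heat bath. Both proofs rest on the decomposition of reflection positive functions on the circle and the line into the resolvent kernels $(\lambda^2-\frac{d^2}{dt^2})^{-1}$.
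\end{abstract}

\section{Introduction}

The \emph{quantum Sherrington--Kirkpatrick model} is given by the Hamiltonian
\[ H_N=-J\sum_{i<j}W_{ij}\sigma_i^z\sigma_j^z-\sum_i\sigma_i^x \quad\mbox{on}\quad(\C^2)^{\otimes N},\]
where the $W_{ij}$ are independent centered Gaussians of variance $1/N$. It is the basic mean field model of a quantum phase transition in a disordered system. Leschke, Manai, Ruder and Warzel single out the location and the nature of its quantum critical point as an important open problem (\cite{LMRW21}). In this paper we locate the point where the gap of the paramagnetic phase closes, and we determine how it closes.

The replica method (\cite{BM80,MH93}) leads to the following problem for one spin. Let $\nu$ be the law of the stationary process $\xi_t\in\{\pm1\}$ which changes sign at rate~$1$. For a bounded even function $L\ge0$ on $\R$, let $\la\cdot\ra_L$ be the limit, for $\ell\to\infty$, of the probability measures proportional to
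\begin{equation}\label{eq:chain}
\exp\Big(\frac12\int_{-\ell}^\ell\int_{-\ell}^\ell L(u-v)\xi_u\xi_v\,du\,dv\Big)\,d\nu(\xi),
\end{equation}
and put $\Gamma(L)(t):=\la\xi_0\xi_t\ra_L$. By Griffiths' inequalities the limit exists and $\Gamma$ is monotone. Iteration from $G=0$ therefore leads to the minimal non-negative solution $G=G_J$ of
\begin{equation}\label{eq:MH} G=\Gamma(J^2G).\end{equation}
We shall see that $G_J(t)=\int_{[0,\infty)} e^{-\lambda|t|}\,d\mu_J(\lambda)$ for a probability measure $\mu_J$. We call $\Delta_J:=\min\operatorname{supp}\mu_J$ the \emph{gap} and $\chi_J:=\int_\R G_J$ the \emph{local susceptibility}. Our first main result confirms the predictions of Miller and Huse (\cite{MH93}).

\begin{thm}[Critical behavior]\label{thm:1}
There is a unique $J_c>0$ with $J_c\chi_{J_c}=1$. It lies in $[\frac12,1]$, and the following assertions hold:
\begin{itemize}
\item[\rm(i)] $\Delta_J>0$ for $J<J_c$, and
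\[\Delta_J\asymp 1-J\chi_J\asymp\Big(\frac{J_c-J}{|\log(J_c-J)|}\Big)^{1/2}\quad\mbox{for}\quad J\uparrow J_c.\]
\item[\rm(ii)] $G_J\uparrow G_{J_c}$ for $J\uparrow J_c$, and there is a constant $A\in(0,\infty)$ with
\[G_{J_c}(t)\sim At^{-2}\quad(t\to\infty),\qquad \mu_{J_c}([0,\lambda])\sim\tfrac12A\lambda^2\quad(\lambda\downarrow0).\]
\end{itemize}
\end{thm}

Our second main result connects \eqref{eq:MH} with $H_N$ without replicas. In particular, it excludes a first order transition of the ground state below $J_c$. To select the equilibrium state we use an infinitesimal heat bath: each $\sigma_i^z$ is coupled linearly, with constants $(\delta2^{-j})^{1/2}$, to its own harmonic oscillators of frequencies $j=1,2,\dots$. Let $G_{N,\beta,\delta}$ be the disorder average of the imaginary time autocorrelation function of $\sigma_1^z$ at inverse temperature $\beta$ (see Section~\ref{sec:glass}).

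\begin{thm}[The paramagnetic ground state]\label{thm:2}
For $0<J<J_c$ and $t\in\R$,
\[\lim_{\beta\to\infty,\ \delta\downarrow0}\ \lim_{N\to\infty}G_{N,\beta,\delta}(t)=G_J(t).\]
For $J\le J_c$, and without any bath,
\[\lim_{N\to\infty}\frac1N\E\min\operatorname{Spec}H_N=-1-\frac12\int_0^Ju\int_\R G_u(t)^2\,dt\,du.\]
\end{thm}

Thus $\Delta_J$ is the threshold of the limiting spectral measure of a spin, and $G_{J_c}$ is reached from the paramagnetic side. We make no claim about $J>J_c$ or about the level spacing of $H_N$.

The starting point is an idea from the work of Neeb and \'Olafsson on KMS conditions \cite{NO19}, which builds on \cite{KL81,NO15}. Form-valued KMS functions correspond to reflection positive functions on the circle, and these are superpositions of resolvent kernels, so that their Fourier coefficients are values of Stieltjes functions. We apply this to the pair consisting of a spin and the field acting on it. On the line, it shows that the self-energy is a Pick function. On the circle, for $N$ spins, it gives an a priori bound on the self-overlap, and harmonic oscillators used as probes exclude a breaking of time translations. The logarithm appears because the linearization of \eqref{eq:MH} describes a killed random walk which becomes marginally recurrent at $J_c$.

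Section~\ref{sec:rp} contains the facts on reflection positivity. Theorem~\ref{thm:1} is proved in Sections~\ref{sec:line} and~\ref{sec:crit}, and Theorem~\ref{thm:2} in Section~\ref{sec:glass}. An appendix provides the correlation inequalities.

The arguments of \cite{MH93}, and the parallel ones of Ye, Sachdev and Read for rotors (\cite{YSR93}), are not rigorous. On the mathematical side, the free energy is known to exist (\cite{Cr07}) and to satisfy Parisi formulas (\cite{AB20,MW24}); the time translation invariant form of the formula in \cite{MW24} assumes self-averaging of the self-overlap. Spin glass order is absent for $\beta J<1$ (\cite{LRRS21}) and present at low temperature and weak field (\cite{LMRW21}). Closest to the present paper is the recent work of Manai and Warzel. They determine the phase boundary of a modified, self-overlap corrected model (\cite{MW26a}), and they use correlation inequalities to exclude replica order for $H_N$ at sufficiently strong field (\cite{MW26b}). We know of no earlier rigorous result on the critical behavior at zero temperature.

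\medskip\noindent
\textbf{Notation:} We put $\theta:=J^2$, $\hat f(\omega):=\int f(t)e^{-i\omega t}\,dt$ and $\la X;Y\ra:=\la XY\ra-\la X\ra\la Y\ra$. We write $f\asymp g$ if $f/g$ lies between two positive constants. Inequalities between functions or kernels are pointwise.

\tableofcontents

\section{Reflection positive functions and Stieltjes functions}\label{sec:rp}

In this section $0<\beta\le\infty$, and $\T_\beta:=\R/\beta\mathbb Z$, resp., $\T_\infty:=\R$. We write $D_\lambda>0$ for the convolution kernel of $(\lambda^2-\frac{d^2}{dt^2})^{-1}$ on $\T_\beta$. On the line, $D_\lambda(t)=e^{-\lambda|t|}/2\lambda$.

\begin{defn} A bounded continuous even function $F\colon\T_\beta\to\R$ is \emph{reflection positive} if the kernel $F(t+s)$, $0\le t,s<\beta/2$, is positive definite.
\end{defn}

We use the following integral representation. For $\beta<\infty$ see \cite{KL81,NO15} and \cite[\S4]{NO19}; for $\beta=\infty$ it is the Bernstein--Widder Theorem.

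\begin{prop}\label{prop:rep} A reflection positive function has the form $F=c+\int_{(0,\infty)}D_\lambda\,d\rho(\lambda)$ with $c\ge0$ and a positive measure $\rho$.
\end{prop}

In particular $F\ge0$. Since $D_\lambda$ is convex on $(0,\beta)$ with $D_\lambda'(0+)=-\frac12$, the mass of $\rho$ is $-2F'(0+)$. For $\beta<\infty$ and $\omega_n:=2\pi n/\beta\neq0$, we obtain an infrared bound (cf.\ \cite{DLS78}):
\begin{equation}\label{eq:ir}
\hat F(\omega_n)=\int\frac{d\rho(\lambda)}{\lambda^2+\omega_n^2}\le\frac{-2F'(0+)}{\omega_n^2}.
\end{equation}

\begin{rem}\label{rem:proc} A process which is invariant under $t\mapsto-t$ is called reflection positive if each real square integrable function of the path on $[0,\beta/2]$ has a non-negative scalar product with its mirror image. This holds for $\nu$ and its periodic version by the Markov property, and for centered Gaussian processes with reflection positive covariance (\cite{KL81}, \cite[\S6.2]{GJ87}). It is preserved by independent products. It is also preserved by densities $\exp\int V_t\,dt$, where $V_t$ is a fixed function of the state at time $t$ and the domain is symmetric. If the process is stationary and $X_t$ is a fixed function of the state at time $t$, continuous in mean square, then $t\mapsto\la X_0X_t\ra$ is reflection positive.
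\end{rem}

A \emph{Stieltjes function} is a function $g(z)=\int_{[0,\infty]}\frac{1+y}{z+y}\,d\tau(y)$ with a finite positive measure $\tau$. Equivalently, $g$ is holomorphic on $\C\setminus(-\infty,0]$, non-negative on $(0,\infty)$, and $\Im g\le0$ on the upper half plane $\C_+$ (\cite[Ch.~7]{SSV12}).

\begin{lem}\label{lem:seq} Let $\beta<\infty$. The sequences $(g(\omega_n^2))_{n\ge1}$ with $g$ Stieltjes form a convex cone which is closed under pointwise limits. A polynomial in Stieltjes functions which vanishes at all $\omega_n^2$ vanishes identically.
\end{lem}

\begin{proof} The value $g(\omega_1^2)$ controls the mass of $\tau$, so that the first assertion follows from the compactness of $[0,\infty]$. For $\Re\omega\ge1$ we have $|\omega^2+y|=|\omega+i\sqrt y||\omega-i\sqrt y|\ge1$, hence $g(\omega^2)=O(|\omega|^2)$. After division by a power of $\omega$, the polynomial is bounded on this half plane, and its zeros $\omega_n$ violate the Blaschke condition.
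\end{proof}

The next lemma enters the proofs of both theorems. It is a form of the causality of the self-energy, familiar in physics since \cite{Lu61}.

\begin{lem}\label{lem:key} Let $g\ne0$ be a Stieltjes function with $g(\infty)=0$ such that $g+(Jg-\alpha)^2g$ is Stieltjes for every $\alpha\in\R$. Then $J|g|\le1$, and $r:=1/g+\theta g$ satisfies $\Im r\ge0$ on $\C_+$.
\end{lem}

\begin{proof} On $\C_+$ we have $\Im g<0$, and $\Im(g+(Jg-\alpha)^2g)$ is a non-positive quadratic polynomial in $\alpha$. Therefore
\[0\le\Im g\cdot\Im(g+\theta g^3)-\theta(\Im (g^2))^2=(\Im g)^2(1-\theta|g|^2).\]
It remains to note that $\Im r=(1-\theta|g|^2)\Im(1/g)$.
\end{proof}

\section{The self-consistent spin on the line}\label{sec:line}

In this section and the next we use $\theta$ as the parameter and write $G$, $\chi$ and $L:=\theta G$ for the corresponding objects. The state $\la\cdot\ra_L$ is translation invariant. Its correlation functions are suprema over $\ell$, so they are continuous under increasing limits in $L$. Hence $G$ is increasing and left continuous in $\theta$. Moreover,
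\begin{equation}\label{eq:basic}
e^{-2|t|}\le G(t)\le1=G(0),\qquad |G(t)-G(s)|\le\la|\xi_t-\xi_s|\ra_L=1-G(t-s).
\end{equation}

\subsection{Continuation in the coupling}

For even $f\ge0$ and $a\in[0,1]$, we put $|f|_a:=\int f(t)\cosh(at)\,dt$. This is multiplicative under convolution. Let $\theta(a):=\sup\{\theta\colon\theta|G|_a^2<1\}$ and $\theta_c=J_c^2:=\theta(0)$.

\begin{lem}\label{lem:cont} We have $0<\theta(a)\le1$ and $\theta_c\ge\frac14$. The function $\theta\mapsto\theta|G|_a^2$ is continuous on $[0,\theta(a)]$ and equals $1$ at $\theta(a)$.
\end{lem}

\begin{proof} As $\chi\ge1$, we have $\theta(a)\le1$. Let $y:=|G|_a$ be finite with $\theta y^2<1$, which holds for $\theta=0$. Iterating \eqref{eq:SL} gives
\[|\Gamma(L+M)|_a\le\frac y{1-y|M|_a}\quad\mbox{for}\quad M\ge0,\ y|M|_a<1.\]
For $\theta'>\theta$, the iterates of $F\mapsto\Gamma(\theta'F)$ starting at $G$ increase, and their norms are bounded by the iterates of $u\mapsto y/(1-y(\theta'u-\theta y))$ starting at $y$. For $\theta'=\theta$ this map has the fixed point $y$, with slope $\theta y^2<1$. For $\theta'$ close to $\theta$ it thus has a fixed point $y+O(\theta'-\theta)\ge y$, which bounds the norm of the minimal solution. Together with left continuity, this proves $\theta(a)>0$ and the last assertion. For $a=\theta=0$ and $\theta'<\frac14$, the map $u\mapsto1/(1-\theta'u)$ preserves $[1,2]$, so that $\theta_c\ge\frac14$.
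\end{proof}

We fix $\theta_0:=\theta(1)/2$. Until the end of Section~\ref{sec:crit}, we assume $\theta_0\le\theta\le\theta_c$, and $c,C$ denote positive constants independent of $\theta$ and $a$. Then $\chi\asymp1$, and
\[\eps:=1-\theta\chi^2\asymp1-J\chi\]
decreases continuously to $0$ for $\theta\uparrow\theta_c$.

\subsection{The self-energy}

\begin{prop}\label{prop:pick} The function $G$ is reflection positive, so that $\hat G(\omega)=g(\omega^2)$ with $g(z)=\int(\lambda^2+z)^{-1}d\rho(\lambda)$ and $d\rho=2\lambda\,d\mu_J$. The following assertions hold:
\begin{itemize}
\item[\rm(i)] $r:=1/g+\theta g$ is concave on $(-\Delta^2,\infty)$, with $r'\ge\frac14$.
\item[\rm(ii)] $G*G\le2G/J$.
\item[\rm(iii)] $\Delta\le2\eps$.
\item[\rm(iv)] $1-\theta g(z)^2\asymp(\eps^2+r(z)-r(0))^{1/2}$ for $0\le z\le1$.
\end{itemize}
\end{prop}

\begin{proof} Let $M$ be reflection positive and let $h$ be a centered Gaussian process with covariance $M$, independent of $\xi$. The joint law, weighted with $\exp\int_{-\ell}^\ell h_t\xi_t\,dt$, is reflection positive (Remark~\ref{rem:proc}). Its $\xi$-marginal is \eqref{eq:chain} with $M$ in place of $L$. Hence $\Gamma(M)$ is reflection positive, and by iteration so is $G$, for every $J$.

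Now take $M=\theta G$. Given $\xi$, the process $h/J$ is Gaussian with mean $JG*(1_{[-\ell,\ell]}\xi)$ and covariance $G$. For $\ell\to\infty$, the covariance of $h/J-\alpha\xi$ therefore converges to an integrable reflection positive function with Fourier transform $(g+(Jg-\alpha)^2g)(\omega^2)$. So Lemma~\ref{lem:key} applies.

(i) The Pick function $r$ is real and analytic on $(-\Delta^2,\infty)$. Its Nevanlinna representation gives $r'(z)=c_0+\int(z-y)^{-2}d\sigma(y)$ with $\sigma\ge0$ supported in $(-\infty,-\Delta^2]$. Here $c_0=\lim_{z\to\infty}r(z)/z=1/\rho(\R_+)$, and $\rho(\R_+)=-2G'(0+)\le4$ by \eqref{eq:basic}.

(ii) As $J|g|\le1$, the function $2g/J-g^2$ is non-negative on $(0,\infty)$ and has the imaginary part $2(1/J-\Re g)\Im g\le0$ on $\C_+$. It is thus a bounded Stieltjes function vanishing at infinity. Hence $2G/J-G*G$ is a superposition of the positive functions $D_\lambda$.

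(iii), (iv) We use the identity
\begin{equation}\label{eq:square} r-2J=(1-Jg)^2/g.\end{equation}
It shows that $r\ge2J$ on $(-\Delta^2,\infty)$, so that $\Delta^2/4\le r(0)-2J\le\eps^2$ by (i). By the Cauchy--Schwarz inequality, $4=(\int\lambda^{-1}d\rho)^2\le g(1)(4+\chi)$. Hence $g\asymp1$ on $[0,1]$, and \eqref{eq:square} implies (iv).
\end{proof}

\subsection{The linearized equation}

We consider the kernels
\[T(t,w):=\frac12\int_\R\la\xi_0\xi_t;\xi_u\xi_{u+w}\ra_L\,du,\qquad P(t,w):=\frac{(G*G)(t-w)+(G*G)(t+w)}2.\]
Both are symmetric and even in each variable, and on even functions $P$ is convolution with $G*G$. The difference $Q:=P-T$ is $-\frac12\int u_4(0,t,u,u+w)\,du$, where $u_4$ is the fourth cumulant of $\xi$. The inequalities of Griffiths and Lebowitz give $T\ge0$ and $Q\ge0$. For $\theta<\theta_c$, the operator
\[S:=(1-\theta T)^{-1}=\sum_{k\ge0}(\theta T)^k\]
is therefore symmetric, positivity preserving, and bounded on $L^1$ and $L^\infty$. A dot denotes the left derivative in $\theta$.

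\begin{lem}\label{lem:diff} On $[\theta_0,\theta(a))$, the map $\theta\mapsto L$ is locally Lipschitz and left differentiable in $L^1(\cosh(at)\,dt)$, with $\dot L=SG$ and $\dot G=T\dot L$.
\end{lem}

\begin{proof} Let $G_-$ and $L_-$ belong to $\theta-h$, and put $M:=L-L_-\ge0$. We differentiate \eqref{eq:chain} along the segment from $L_-$ to $L$ and let $\ell\to\infty$. Lebowitz' inequality justifies dominated convergence, and we get $G-G_-=T_hM$, where $T_h$ is the average of the kernels $T$ along the segment. Here $0\le T_h\le P$, and $T_h\to T$ pointwise by left continuity. As $M=hG_-+\theta T_hM$, we have $M/h=\sum_k(\theta T_h)^kG_-$. This series is dominated by $\sum_k(\theta P)^kG$, whose norm is $|G|_a/(1-\theta|G|_a^2)$.
\end{proof}

\begin{lem}\label{lem:kappa} The function $\kappa:=\theta Q1$ satisfies $\kappa\le CG$ and $\int\kappa\ge c$.
\end{lem}

\begin{proof} We have $\kappa(t)=-\frac\theta2\iint u_4(0,t,y,z)\,dy\,dz$. By \eqref{eq:tree}, it is at most $\theta\chi^2(G+\theta G*G*G+8G*G)(t)$, and Proposition~\ref{prop:pick}(ii) yields the first claim. For $t,y,z\in[0,\frac18]$ we have $-u_4\ge3e^{-1/2}-1>0$ by \eqref{eq:basic}, which yields the second.
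\end{proof}

\section{The critical behavior}\label{sec:crit}

We first express $\dot\eps$ through a Green's function. The lower bound on $r'$ then makes $1/\eps$ integrable in $\theta$, which leads to a matching upper bound on $r'$.

\subsection{A killed random walk}

Let $\theta<\theta_c$. Since $\theta T1=1-\eps-\kappa$, the kernel $\theta T$ describes a walk which is stopped with probability $\eps$ and killed with probability $\kappa$ in each step. The probability that it is never killed is
\begin{equation}\label{eq:s} s:=\eps S1=1-S\kappa\in[0,1].\end{equation}
We compare it with the free walk, whose Green's function is
\[V:=\sum_{k\ge1}(\theta G*G)^{*k},\qquad \hat V=\frac{\theta\hat G^2}{1-\theta\hat G^2}.\]
Note that $0\le V\le V(0)$ and $V(0)\ge\theta\int G^2\ge c$.

\begin{prop}\label{prop:walk} We have $-\eps\dot\eps\asymp1/V(0)$.
\end{prop}

\begin{proof} From $\eps=1-(\int L)^2/\theta$ we get $-\dot\eps=2\chi\int\dot L-\chi^2$. As $\int\dot L\ge\chi$, Lemma~\ref{lem:diff} shows that $-\eps\dot\eps\asymp\eps\int SG=\int Gs$.

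Put $v:=\theta Qs$ and $\gamma:=\int v=\int\kappa s$. Then $0\le v\le\kappa\le CG$ and $\gamma\le C\int Gs$. The integrable function $1-s=S\kappa$ satisfies $(1-\theta P)(1-s)=\kappa-\theta Q(1-s)=v$, so that
\begin{equation}\label{eq:pot} 1-s=v+V*v.\end{equation}
Integration against $G$ gives
\[\chi\le\int Gs+(1+\chi V(0))\gamma\le CV(0)\int Gs,\]
which is the lower bound.

For the upper bound, we note that $\theta(\chi^2-\hat G^2)\le1-\theta\hat G^2$ implies
\begin{equation}\label{eq:energy}
\int(G*G)\cdot(V(0)-V)=\frac1{2\pi}\int\hat V(\chi^2-\hat G^2)\le\frac1{2\pi}\int\hat G^2\le\chi.
\end{equation}
With \eqref{eq:pot} and $v\le CG$, this leads to
\[\chi\ge\int G\cdot(V*v)=\chi V(0)\gamma-\int(G*v)\cdot(V(0)-V)\ge\chi V(0)\gamma-C,\]
so that $\gamma\le C/V(0)$. It remains to show that $\int Gs\le C\gamma$. The even function $\psi:=G/\chi-\kappa/\!\int\kappa$ has integral zero, and $|\psi|\le CG$ by Lemma~\ref{lem:kappa}. Hence
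\[|\hat\psi(\omega)|=\Big|\int\psi(t)(1-\cos\omega t)\,dt\Big|\le C(\chi-\hat G(\omega)).\]
From \eqref{eq:pot}, \eqref{eq:energy} and $|\hat v|\le\gamma$ we now obtain $|\int\psi s|=|\int\psi\cdot(v+V*v)|\le C\gamma$. Since $\int\psi s=\chi^{-1}\int Gs-\gamma/\!\int\kappa$, this completes the proof.
\end{proof}

By Proposition~\ref{prop:pick}(i),(iv) and the monotonicity of $g$, we have $1-\theta\hat G(\omega)^2\ge c(\eps+\min(|\omega|,1))$. Therefore
\begin{equation}\label{eq:apriori}
V(0)\le C\log\frac2\eps,\quad\mbox{and hence}\quad\int_{\theta_0}^{\theta_c}\frac{d\theta}\eps\le C\int_0^1\log\frac2\eps\,d\eps<\infty.
\end{equation}

\subsection{An upper bound for the self-energy}

\begin{prop}\label{prop:upper} We have $\Delta\ge c\eps$, and $r(z)-r(0)\le Cz$ for $z\ge0$.
\end{prop}

\begin{proof} Fix $a\in(0,1]$. For $\theta\le\theta(a)$, the number $y:=|G|_a$ is finite, so that $\Delta\ge a$ and $y=g(-a^2)$. We consider
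\[d:=r(0)-r(-a^2)=\frac{(y-\chi)(1-\theta\chi y)}{\chi y}.\]
As $Jy\le1$, we have $1-\theta\chi y\ge1-J\chi\ge\eps/2$, hence $y-\chi\le Cd/\eps$. For $\theta<\theta(a)$, Lemma~\ref{lem:diff} yields
\[\frac{\partial}{\partial\theta}\Big(\frac1y+|L|_a\Big)=\frac{|P\dot L|_a-|T\dot L|_a}{y^2}=\frac{|Q\dot L|_a}{y^2},\]
and likewise for $a=0$. Further, $|Q\dot L|_a\ge|Q\dot L|_0$, and $|Q\dot L|_0=\theta^{-1}\int G\cdot S\kappa\le\chi/\theta$ by \eqref{eq:s}. It follows that
\[\dot d\le|Q\dot L|_0\,(\chi^{-2}-y^{-2})\le Cd/\eps.\]
At $\theta_0$ we have $d\le y-\chi\le a^2|G|_1$. Gronwall's Lemma and \eqref{eq:apriori} now give $d\le Ca^2$ on $[\theta_0,\theta(a)]$. At the right endpoint $Jy=1$, so that $d=(1-J\chi)^2/\chi$. Thus $\eps\le C_1a$ at $\theta(a)$, for a constant $C_1\ge1$.

Given $\theta<\theta_c$, we choose $a:=\eps/2C_1$. Then $\theta<\theta(a)$ because $\eps$ is decreasing, so that $\Delta\ge a$. The concavity of $r$ implies $r(z)-r(0)\le zd/a^2\le Cz$ for $z\ge0$. This bound extends to $\theta_c$ because $G$ is left continuous in $L^1$.
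\end{proof}

\subsection{Proof of Theorem~\ref{thm:1}}

The assertions on $J_c$ follow from Lemma~\ref{lem:cont} and the monotonicity of $\chi$.

(i) Propositions~\ref{prop:pick}(iii) and~\ref{prop:upper} give $\Delta\asymp\eps$. As $G$ increases with $J$, the gap is positive for all $J<J_c$. Proposition~\ref{prop:pick}(iv) now reads $1-\theta\hat G(\omega)^2\asymp\eps+|\omega|$ for $|\omega|\le1$, so that $V(0)\asymp\log(2/\eps)$. Integrating the relation in Proposition~\ref{prop:walk}, we get
\[\theta_c-\theta\asymp\int_0^\eps u\log\frac2u\,du\asymp\eps^2\log\frac2\eps,\]
which proves (i).

(ii) At $\theta_c$ we have $r(0)=2J$. By concavity and Proposition~\ref{prop:upper}, the limit $r'(0+)\in[\frac14,\infty)$ exists. By \eqref{eq:square}, $\chi-g(z)\sim\pi A\sqrt z$ for $z\downarrow0$, where $\pi A:=(r'(0+)/J^3)^{1/2}$. Put $dm:=\lambda^{-2}d\rho$ and $m_t(E):=t\,m(E/t)$. For every $z>0$ and $t\to\infty$,
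\[\int\frac{dm_t(\lambda)}{\lambda^2+z}=\frac tz\big(\chi-g(z/t^2)\big)\to\frac{\pi A}{\sqrt z}=\int_0^\infty\frac{2A\,d\lambda}{\lambda^2+z}.\]
Hence $(1+\lambda^2)^{-1}dm_t$ converges weakly on $[0,\infty]$ to $2A(1+\lambda^2)^{-1}d\lambda$. We conclude that
\[t^2G(t)=\int\tfrac12\lambda e^{-\lambda}\,dm_t(\lambda)\to A,\qquad t^2\mu_J([0,1/t])=\int_{[0,1]}\tfrac12\lambda\,dm_t(\lambda)\to\tfrac12A.\]
This completes the proof.\qed

\section{Reflection positivity on the circle and the spin glass}\label{sec:glass}

In this section $\beta<\infty$, and $\nu$ is the flip process conditioned to be $\beta$-periodic. We write $(\cdot,\cdot)$ for the scalar products of $L^2(\T_\beta)$ and $L^2(\T_\beta^2)$, and $\|\cdot\|_2$, resp., $\|\cdot\|$ for their norms. An even function $L$ is identified with the kernel $L(t-u)$. For $h\in\R$, we put
\[\Lambda(L,h):=\log\int e^{\frac12(\xi,L*\xi)+h\int\xi}\,d\nu(\xi).\]
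Let $\la\cdot\ra_{L,h}$ be the corresponding state and $\Gamma_\beta(L)(t):=\la\xi_0\xi_t\ra_{L,0}$.

Integrating out the oscillators produces the kernel $B:=\sum_{j\ge1}x_j2^{-j}D_j$ with $x_j=\delta$. We allow all $x\in[0,2\delta]^\N$, where $\delta\le\frac12$, so that $\int B\le2\delta$. We extend $W$ to a symmetric matrix with independent centered Gaussian diagonal entries of variance $2/N$. For $N$-tuples of paths $\xi,\xi'$, we put
\[R'(t,u):=\frac1N\sum_i\xi_i(t)\xi_i'(u),\qquad R:=R'|_{\xi'=\xi},\qquad U(\xi):=\frac J2\sum_{i,k}W_{ik}(\xi_i,\xi_k).\]
Then $\E\,U(\xi)U(\xi')=\frac{N\theta}2\|R'\|^2$. Let
\[Z:=\int e^{U+\frac N2(B,R)}\,d\nu^{\otimes N},\qquad p_N:=\frac1N\E\log Z,\]
and let $\la\cdot\ra$ be the associated Gibbs measure. By definition, $G_{N,\beta,\delta}(t)=\E\la R(t,0)\ra$ for $x_j=\delta$. For $B=0$, the Feynman--Kac formula (\cite{LRRS21}) gives
\begin{equation}\label{eq:FK} N^{-1}\E\log\tr e^{-\beta H_N}=\log(2\cosh\beta)+p_N.\end{equation}
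We shall use that $\log Z$ is an $O(\sqrt N)$-Lipschitz function of standard Gaussians, also if the paths are restricted to a fixed set. So Gaussian concentration applies (\cite{Ta11}).

\subsection{Comparison of the circle with the line}

Let $G^\beta$ be the minimal solution of $G^\beta=\Gamma_\beta(B+\theta G^\beta)$, and put $\chi^\beta:=\int_{\T_\beta}G^\beta$.

\begin{lem}\label{lem:ring} Let $J<J_c$. For $\beta\to\infty$ and $\delta\to0$ we have $G^\beta-G_J\to0$ in $L^1(-\frac\beta2,\frac\beta2)$ and pointwise, uniformly in $x$. In particular, $J\chi^\beta<1$ eventually.
\end{lem}

\begin{proof} We consider the restriction of $G=G_J$ to $[-\frac\beta2,\frac\beta2]$ as a function on $\T_\beta$. Let $F_n$ be the iterates converging to $G^\beta$, and put $e_n:=\int(F_n-G)_+$. We apply Lemma~\ref{lem:ising}(i) to $F_{n+1}$, retaining only the chain on $I:=[-\frac\beta4,\frac\beta4]$ with the interaction $\min(B+\theta F_n,\theta G)$. The correlations of this chain are at most $G$. Integration over $\T_\beta$ gives
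\[e_{n+1}\le(\chi+e_{n+1})(\eta+\theta\chi e_n),\qquad \eta:=2G(\tfrac\beta4)+2\chi\delta+\theta\int_I\int_{\T_\beta\setminus I}G(u)G(u-v)\,dv\,du,\]
where the first term of $\eta$ comes from the two endpoints of $I$. As $\eta\to0$ and $\theta\chi^2<1$, induction shows that eventually $e_n\le2\chi\eta/(1-\theta\chi^2)$ for all $n$.

Conversely, Griffiths' inequality compares the circle with any fixed interval. By induction, $\liminf F_n$ is at least the $n$th iterate on the line. This proves convergence in $L^1$. Pointwise convergence follows because \eqref{eq:basic} also holds for $G^\beta$.
\end{proof}

\subsection{The structure of the self-overlap}

From now on $\beta$ is fixed, and constants do not depend on $N$. Let $\Pi_d$ be the projection onto the frequencies $|n|\le d$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:tail}
\|R'-\Pi_dR'\Pi_d\|^2\le\beta\tr\big((R(\xi)+R(\xi'))(1-\Pi_d)\big).
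\end{equation}

Let $N\beta\tau$ be the Gibbs mean of the total number of jumps. The relative entropy of $\la\cdot\ra$ with respect to $\nu^{\otimes N}$ is at most $N\beta(J\|W\|_{\rm op}+1)$, and the number of jumps has exponential moments under $\nu$. By the entropy inequality, $\tau\le C(1+\|W\|_{\rm op})$. All moments of $\|W\|_{\rm op}$ are bounded in $N$. For fixed $N$ and $W$, two jumps occur in $[0,t]$ with probability $O(t^2)$. For $|a_i|\le1$, the reflection positive function $F(t)=N^{-2}\sum_{i,k}a_ia_k\la\xi_i(t)\xi_k(0)\ra$ therefore satisfies $-2F'(0+)\le4\tau/N$. Likewise, $\la R\ra$ is a reflection positive function with $-2\la R\ra'(0+)\le4\tau$. For $\varphi_n(t):=\sqrt{2/\beta}\cos\omega_nt$, $n\ge1$, we obtain from \eqref{eq:ir}
\begin{equation}\label{eq:modes}
\Big\la\Big(\frac1N\sum_ia_i(\xi_i,\varphi_n)\Big)^2\Big\ra\le\frac{4\tau}{N\omega_n^2},\qquad \E\la\tr R(1-\Pi_d)\ra\le\frac Cd.
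\end{equation}
In view of \eqref{eq:tail}, the laws of $R$ under $\E\la\cdot\ra$ are tight in $L^2(\T_\beta^2)$.

\begin{lem}\label{lem:conc} Every sequence $N\to\infty$ has a subsequence along which $\E\la\|R-\la R\ra\|^2\ra\to0$ for almost all $x$.
\end{lem}

\begin{proof} Put $Y_j(t):=\int R(t,u)D_j(t-u)\,du$. The Gibbs mean of $\int Y_j=(D_j,R)$ is bounded, and its derivative in $x_j$ is $N2^{-j-1}$ times the Gibbs variance $\Var(\int Y_j)$. Integration over $x$ shows that $\E\Var(\int Y_j)\to0$ along a subsequence, for all $j$ and almost all $x$. We may assume that all $x_j>0$.

For the other Fourier modes of $Y_j$ we restore the oscillators. Let $\phi_{ij}$ be independent Gaussian processes with covariance $D_j$ and $c_j^2:=x_j2^{-j}$. The weight $\exp(U+\sum_{i,j}c_j(\xi_i,\phi_{ij}))$ defines a reflection positive process with $\xi$-marginal $\la\cdot\ra$. Given $\xi$, the $\phi_{ij}$ are independent with mean $c_jD_j*\xi_i$ and covariance $D_j$. For $X_t:=N^{-1}\sum_i\xi_i(t)\phi_{ij}(t)$, we thus get the reflection positive function
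\[F(t):=\la X_0X_t\ra=c_j^2\la Y_j(0)Y_j(t)\ra+N^{-1}\la R(t,0)\ra D_j(t).\]
Here $Y_j=N^{-1}\sum_i\xi_i\cdot(D_j*\xi_i)$, and the functions $D_j*\xi_i$ are uniformly bounded and Lipschitz. Counting jumps as above gives $-F'(0+)\le C(1+\tau)/N$. Both summands of $F$ are positive definite, so \eqref{eq:ir} yields $\E\la|\hat Y_j(\omega_n)|^2\ra\to0$ for $n\ne0$.

The symmetric kernels $M$ with $\E\Var((M,R))\to0$ form a closed subspace. Let $K$ be a symmetric kernel orthogonal to it. By what we have shown, $\int K(t,t+w)D_j(w)\,dw=0$ for all $j$ and almost all $t$. The $D_j$ are total in the even functions: for even $f$, the product $(f,D_j)$ is a positive multiple of $\int_0^\beta f(w)e^{-jw}dw$, and Weierstra\ss' Theorem applies. Hence $K(t,t+w)=-K(t,t-w)$ almost everywhere. By symmetry, $f_w(t):=K(t,t-w)$ satisfies $f_w(t+w)=-f_w(t)$, which forces $f_w=0$ if $w/\beta$ is irrational. So $K=0$, and the lemma follows from \eqref{eq:tail} and \eqref{eq:modes}.
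\end{proof}

Let $\mathcal L$ be the set of even functions $L\ge0$ in $L^2(\T_\beta)$ with $\int L\le J$.

\begin{prop}\label{prop:struct} Suppose that, along a sequence, $\E\la\|R-\la R\ra\|^2\ra\to0$ and the law of $R$ converges to $\pi$. Then every $K\in\operatorname{supp}\pi$ satisfies $\theta K=L+q$, where $L\in\mathcal L$, $q\ge0$ is a constant, and $q\,(J-\int L)=0$.
\end{prop}

\begin{proof} The measure $\pi$ is also the limit law of $\la R\ra$. So $K$ is a non-negative even function, and $K_n:=\hat K(\omega_n)=g(\omega_n^2)$, $n\ge1$, for a Stieltjes function $g$ with $g(\infty)=0$ (Lemma~\ref{lem:seq}).

Fix $n\ge1$, and put $m_i:=(\xi_i,\varphi_n)$ and $M_l:=N^{-1}m^\top W^lm$, so that $M_0=(\varphi_n,R\varphi_n)$. Let $f\ge0$ be a bounded Lipschitz function of $R$. For $l=0,1$, Gaussian integration by parts gives
\[\E\la fM_{l+1}\ra=l\,\tfrac{N+1}N\,\E\la fM_0\ra+J\,\E\la f\cdot(R\varphi_n,w_l)\ra-J\,\E\la f\cdot(w_0',w_l')\ra,\]
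where $w_l:=N^{-1}\sum_i(W^lm)_i\xi_i$ and $w_l':=N^{-1}\sum_i(W^lm)_i\xi_i'$ for an independent replica $\xi'$. Both have norm at most $\beta\|W\|_{\rm op}^l$. By \eqref{eq:modes} with $a_i=\xi_i'(t)$, we have $\E\la\|w_0'\|_2^2\ra\to0$, so the last term vanishes in the limit. As $\varphi_n$ is an eigenvector of $\la R\ra$, we may replace $R\varphi_n$ by $M_0\varphi_n$, and $(\varphi_n,w_l)=M_l$. Applying the resulting relations to $f$ and $fM_0$, we find
\[\E\la f\cdot(M_2-2\alpha M_1+\alpha^2M_0)\ra\to\int f(K)\big(K_n+(JK_n-\alpha)^2K_n\big)\,d\pi(K).\]
On the left we may replace $f(R)$ by $f(\la R\ra)$. The remaining Gibbs mean is the $n$th Fourier coefficient of the reflection positive function $N^{-1}\la\xi(t)^\top(W-\alpha)^2\xi(0)\ra$. Letting $f$ concentrate at a point $K\in\operatorname{supp}\pi$, we conclude from Lemma~\ref{lem:seq} that $g+(Jg-\alpha)^2g$ is Stieltjes for all $\alpha$. Hence $Jg\le1$ by Lemma~\ref{lem:key}.

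It follows that $\theta g(z)=\int(\lambda^2+z)^{-1}d\rho(\lambda)$ with $\int\lambda^{-2}d\rho\le J$. So $\theta K$ differs by a constant from $L_0:=\int D_\lambda\,d\rho\in\mathcal L$. If $\int\theta K\le J$, we take $L:=\theta K$. Otherwise we take $L:=L_0+(J-\int L_0)/\beta$.
\end{proof}

\subsection{The pressure}

With a standard Gaussian $\zeta$, we define
\[\Psi(L,q):=\E\,\Lambda(B+L,\sqrt q\,\zeta)-\frac{\|L\|^2}{4\theta}-\frac{\beta q}{2J}\quad\mbox{for}\quad L\in\mathcal L,\ q\ge0.\]

\begin{lem}\label{lem:var} If $J\chi^\beta<1$, then $(\theta G^\beta,0)$ is the unique maximizer of $\Psi$.
\end{lem}

\begin{proof} Since $\Psi$ is weakly upper semicontinuous with bounded superlevel sets, a maximizer $(L,q)$ exists. With $h:=\sqrt q\,\zeta$, put $F(t):=\E\la\xi_0;\xi_t\ra_{B+L,h}$. The first order condition in $L$ says that $L$ is the metric projection of $\theta\,\E\la\xi_0\xi_t\ra_{B+L,h}$ onto $\mathcal L$. Hence $L=\theta(F-b)_+$ for a constant $b$. If $q=0$, we may take $b\ge0$, with $b=0$ unless $\int L=J$. If $q>0$, then $\partial_q\Psi=0$ means that $\int F=1/J$, and $\int L\le J$ again forces $b\ge0$.

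For $M:=(L-\theta G^\beta)_+$, inequality \eqref{eq:SL} gives $F\le G^\beta+G^\beta*M*F$. We have $F\le L/\theta+b$, with equality where $M>0$. Since $\chi^\beta\int M\le J\chi^\beta<1$, the terms containing $b$ can be dropped, and we arrive at $M\le G^\beta*M*L$. Integration gives $\int M\le J\chi^\beta\int M$, so that $M=0$.

Therefore $F\le G^\beta$, and $\int F<1/J$ implies $q=0$. Further, $\int L\le\theta\chi^\beta<J$ implies $b=0$. So $L=\theta\Gamma_\beta(B+L)\le\theta G^\beta$, and the minimality of $G^\beta$ gives equality.
\end{proof}

The upper bound below uses Guerra's interpolation (\cite{Gu01}). The lower bound is a conditioned second moment argument (cf.\ \cite{Ta11,PWBM18}).

\begin{prop}\label{prop:press} If $J\chi^\beta<1$ for all $x\in[0,2\delta]^\N$, then $p_N\to p:=\max\Psi$ for all these $x$.
\end{prop}

\begin{proof} \textbf{Upper bound:} The functions $p_N$ and $p$ are equicontinuous in $x$. By Lemma~\ref{lem:conc} and tightness, we may assume the hypotheses of Proposition~\ref{prop:struct}. Let $K\in\operatorname{supp}\pi$, $\theta K=L+q$ and $\Sigma:=\{\|R-K\|<\eta\}$. As $\E\la1_\Sigma\ra$ stays bounded away from $0$, Gaussian concentration shows that restricting $Z$ to $\Sigma$ changes $p_N$ only by $o(1)$.

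In the restricted integral we replace $U$ by $\sqrt u\,U+\sqrt{(1-u)q}\sum_i\zeta_i\int\xi_i$, with independent standard Gaussians $\zeta_i$, and call the resulting pressure $\Phi(u)$. Integration by parts gives
\[\Phi'(u)=\frac1{4\theta}\E\big\la\|\theta R-q\|^2-\|\theta R'-q\|^2\big\ra_u\le\frac{\|L\|^2}{4\theta}+O(\eta).\]
For $u=0$ we insert the factor $e^{\frac N2(L,R-K)}=e^{O(N\eta)}$ and drop the restriction. This gives
\[\Phi(0)\le\E\,\Lambda(B+L,\sqrt q\,\zeta)-\tfrac12(L,K)+O(\eta).\]
Since $\theta(L,K)=\|L\|^2+\beta qJ$, we obtain $\Phi(1)\le\Psi(L,q)+O(\eta)\le p+O(\eta)$.

\textbf{Lower bound:} Let $\nu_*$ be the measure $\la\cdot\ra_{B+\theta G^\beta,0}$, whose covariance is $G^\beta$. Put
\[\Sigma:=\{\|R-G^\beta\|<\eta\},\qquad X:=\int_\Sigma e^{U-\frac{N\theta}4\|R\|^2}\,d\nu_*^{\otimes N}.\]
Then $Z\ge Xe^{N(p-O(\eta))}$ by Lemma~\ref{lem:var}, and $\E X\to1$ by the law of large numbers. Moreover, $\E X^2$ is the integral of $e^{\frac{N\theta}2\|R'\|^2}$ over $\Sigma^2$. On $\Sigma$ we have
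\[\tr R(1-\Pi_d)\le\eta':=\tr G^\beta(1-\Pi_d)+\eta\sqrt{2d+1},\]
so that $\|R'\|^2\le\|\Pi_dR'\Pi_d\|^2+2\beta\eta'$ by \eqref{eq:tail}. For a matrix $Y$ of independent standard Gaussians acting on the range of $\Pi_d$,
\[e^{\frac{N\theta}2\|\Pi_dR'\Pi_d\|^2}=\E_Y\exp\Big(\frac J{\sqrt N}\sum_i(\xi_i,Y\xi_i')\Big).\]
By \eqref{eq:newman}, the integral of this expression over all $\xi$ is, for $\xi'\in\Sigma$, at most $\E_Y\exp(\frac\theta2\chi^\beta(\chi^\beta+\eta)\|Y\|^2)$. For small $\eta$ this is a finite constant. The Paley--Zygmund inequality now shows that $X\ge\frac14$ with probability at least $ce^{-N\theta\beta\eta'}$. By Gaussian concentration, $\liminf p_N\ge p-O(\eta+\sqrt{\eta'})$. We let $\eta\to0$ and then $d\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:2}}

Let $J<J_c$. By Lemma~\ref{lem:ring}, Proposition~\ref{prop:press} applies for large $\beta$ and small $\delta$. The functions $p_N$ and $p$ are convex in $x_j$, and $2^{-j-1}(D_j,G^\beta)$ is a subgradient of $p$. It is continuous in $x_j$ because the unique maximizer of $\Psi$ is weakly continuous in $x_j$. So $p$ is differentiable at $x_j=\delta$, and the derivatives of $p_N$ converge:
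\[(D_j,G_{N,\beta,\delta})\to(D_j,G^\beta)\quad\mbox{for all}\quad j.\]
The $D_j$ are total in the even functions, and the $G_{N,\beta,\delta}$ are uniformly Lipschitz because $\E\tau\le C$. Hence $G_{N,\beta,\delta}\to G^\beta$ pointwise, and Lemma~\ref{lem:ring} proves the first assertion.

Now let $B=0$. For two sufficiently close values of $\theta$, the maximizer belonging to either one is admissible for the other. Comparing them shows that $p$ is Lipschitz in $\theta$, with derivative $\frac14\|G^\beta\|^2=\frac\beta4\int(G^\beta)^2$ almost everywhere, and $p\to0$ for $\theta\to0$. Since
\[0\le\log\tr e^{-\beta H_N}+\beta\min\operatorname{Spec}H_N\le N\log2,\]
the second assertion follows from \eqref{eq:FK}, Lemma~\ref{lem:ring} and dominated convergence. It extends to $J_c$ because $N^{-1}\E\min\operatorname{Spec}H_N$ is Lipschitz in $J$, uniformly in $N$.\qed

\appendix
\section{Correlation inequalities}

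In this appendix we derive the forms of some classical inequalities that were used above. Part (i) below is a variant of the inequalities of Simon, Lieb and Graham (\cite{Si80,Li80,Gr82}). Part (ii) contains Lebowitz' inequality and a version of Aizenman's tree bound (\cite{Ai82}) which survives the continuum limit; see \cite{AG83,Bj13} for related bounds.

Consider an Ising model on a finite multigraph with couplings $j_e\ge0$. We write $\la xy\ra$ for $\la\sigma_x\sigma_y\ra$ in zero field, and $\la x;y\ra^h$ for the truncated function in a field $h=(h_v)\ge0$. Sums run over oriented edges $e=(u,v)$.

\begin{lem}\label{lem:ising} The following assertions hold:
\begin{itemize}
\item[\rm(i)] If $\la\cdot\ra'$ is the zero field state with a set $E$ of edges removed, then
\[0\le\la x;y\ra^h\le\la xy\ra'+\sum_{e\in E}\la xu\ra'\tanh(j_e)\la v;y\ra^h.\]
\item[\rm(ii)] In zero field,
\[0\le-u_4(w,x,y,z)\le2\la wx\ra\la wy\ra\la wz\ra+2\sum_e\frac{\tanh j_e}{\cosh^2j_e}\la wu\ra\la vx\ra\la vy\ra\la vz\ra.\]
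\end{itemize}
\end{lem}

\begin{proof} We use random currents. Let $\Sigma_{X,Y}[f]$ be the sum of $f$ over pairs of currents $n_1,n_2$ with source sets $X,Y$, where a current has the weight $\prod_ej_e^{n(e)}/n(e)!$. We normalize by $\Sigma_{\emptyset,\emptyset}[1]=1$ and read source sets modulo $2$. The current $n_2$ and all connections in $n_1+n_2$ are restricted to edges outside $E$. The Switching Lemma (\cite{Ai82}, \cite[Lemma~2.2]{ADS15}) gives $\Sigma_{X,xu}[1]=\Sigma_{Xxu,\emptyset}[x\leftrightarrow u]$.

(i) For $h=0$, we get $\la xy\ra-\la xy\ra'=\Sigma_{xy,\emptyset}[x\not\leftrightarrow y]$. On this event the cluster of $x$ contains exactly one source. So $n_1$ is odd on some $e=(u,v)\in E$ with $x\leftrightarrow u$. Changing the parity of $n_1(e)$ bounds the contribution of $e$ by $\tanh(j_e)\Sigma_{xyuv,\emptyset}[x\leftrightarrow u]=\tanh(j_e)\la xu\ra'\la vy\ra$.

From now on all currents use all edges. We represent a field by a ghost vertex. By switching, $\la x;y\ra^h=\Sigma_{xy,\emptyset}[x\in\mathcal V]$, where $\mathcal V$ is the set of vertices not connected to the ghost. Conditioning on $\mathcal V$ turns this into $\Sigma_{\emptyset,\emptyset}[1_{x,y\in\mathcal V}\la xy\ra_{\mathcal V}]$, with the zero field state on $\mathcal V$. We apply the case $h=0$ on $\mathcal V$, use Griffiths' inequality for the primed factors, and average.

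(ii) We have $-u_4=2\Sigma_{wx,yz}[w\leftrightarrow y]$ (\cite{Ai82}). Conditioning on the cluster $\mathcal C$ of $y$ gives
\[-u_4=2\Sigma_{\emptyset,yz}\big[\la wx\ra-1_{w,x\notin\mathcal C}\la wx\ra_{\mathcal C^c}\big].\]
By (i), the bracket is at most $1_{w\in\mathcal C}\la wx\ra+\sum_{u\notin\mathcal C,v\in\mathcal C}\la wu\ra\tanh(j_e)\la vx\ra$. Switching gives $\Sigma_{\emptyset,yz}[v\in\mathcal C]=\la vy\ra\la vz\ra$. If $u\notin\mathcal C$ and $v\in\mathcal C$, then both currents vanish on $e$. Allowing all even values on $e$ instead multiplies the weight by $\cosh^2j_e$ and preserves $v\in\mathcal C$. This proves (ii).
\end{proof}

\begin{rem}[Continuum limit] On a grid of mesh $\eta$, the measure $\nu$ is an Ising chain, resp., ring, with $\tanh j_e=e^{-2\eta}$, so that $\cosh^{-2}j_e\le4\eta$. If we replace a path by the step function with the same grid values, then an interaction $L\ge0$ in $L^2_{\rm loc}$ adds ferromagnetic edges, which may be split into parallel ones. For $\eta\to0$, all correlations converge by dominated convergence. So Griffiths' inequalities and Lemma~\ref{lem:ising} carry over to intervals and circles, and in zero field to the line.

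Let $F(t)=\la\xi_0;\xi_t\ra$ belong to the interaction $L$ and, on the circle, to any constant field. For every even $M\ge0$, part (i) with the retained interaction $\min(L,M)$ gives
\begin{equation}\label{eq:SL} F\le\Gamma(M)+\Gamma(M)*(L-M)_+*F,\end{equation}
with $\Gamma_\beta$ in place of $\Gamma$ on the circle. On the line, with $G=\Gamma(L)$, part (ii) becomes
\begin{equation}\label{eq:tree}
-u_4(0,t,y,z)\le2G(t)G(y)G(z)+2\int(L*G+8G)(v)\,G(t-v)G(y-v)G(z-v)\,dv.
\end{equation}
Finally, we have Newman's bound (\cite{Ne75})
\begin{equation}\label{eq:newman}
\log\la e^{(f,\xi)}\ra_{L,0}\le\frac12\|f\|_2^2\int\Gamma_\beta(L).
\end{equation}
Indeed, Griffiths' inequality allows us to replace $f$ by $|f|$. Part (i) with $E=\emptyset$ then bounds the second derivative of $u\mapsto\log\la e^{u(|f|,\xi)}\ra_{L,0}$ by $(|f|,\Gamma_\beta(L)*|f|)$.
\end{rem}

\end{document}
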